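\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}[1]{\ (\textnormal{mod}\ #1)}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\sumtwo}{\operatorname*{\sum\sum}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Bilinear forms with arbitrary functions of modular fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

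\begin{abstract}
Let $g$ be an arbitrary bounded function modulo $q$. We show that a sum $\sum_{m,n}\alpha_m\beta_n g(m\overline n)$, with bounded coefficients and with $m,n$ running up to $q^{1/2+\eta}$, can be large only if $g$ correlates with a Dirichlet character. This holds for every modulus with a power saving, and the exponent $\frac12$ is best possible. We deduce it from a new bound for the fourth moment of arbitrary character sums, and we give applications to determinant congruences, to products of primes in residue classes and to the twisted second moment of Dirichlet $L$-functions.
\end{abstract}

\section{Introduction}
For an integer $q\geq2$, let $G$ be the group of reduced residues modulo $q$ and let $\overline n$ be the inverse of $n$ in $G$. Given $g\colon G\to\C$ and a character $\chi$ modulo $q$, put
\[
\widehat g(\chi):=\frac1{\varphi(q)}\sum_{x\in G}g(x)\overline{\chi}(x),\qquad
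\rho(g):=\max_\chi|\widehat g(\chi)|,\qquad
\|g\|_2^2:=\sum_\chi|\widehat g(\chi)|^2 .
\]
We study the bilinear form
\[
\B_g(M,N):=\sumtwo_{\substack{m\leq M,\ n\leq N,\\ (mn,q)=1}}\alpha_m\beta_n\,g(m\overline n),
\]
where nothing is known about the coefficients except that $|\alpha_m|,|\beta_n|\leq1$.

The mean square of $L(\frac12,\chi)$ times a Dirichlet polynomial is a sum of such forms, and Poisson summation turns the kernel of that problem into Kloosterman fractions $\operatorname{e}(a\overline m/n)$, where $\operatorname{e}(x):=e^{2\pi ix}$ and the inverse is now taken modulo $n$. Duke, Friedlander and Iwaniec~\cite{DFI97} found an amplification argument which saves $N^{\frac1{48}}$ in bilinear forms with these fractions when $M\approx N$. Bettin and Chandee~\cite{BC} raised the saving to $N^{\frac1{20}}$ and allowed an average over $a$. Recently Dong, Robles and Zeindler~\cite{DRZ} reached $N^{\frac1{16}}$, and Pascadi~\cite{Pas} reached $N^{\frac1{12}}$. All these proofs end with an appeal to the algebraic nature of the kernel, through Weil's bound or the Kuznetsov formula. The estimates of~\cite{FKMS} for trace functions rest in the same way on Deligne's theorem.

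For a general kernel and $q^{\frac12}\leq M,N\leq q$, the orthogonality of characters gives
\[
\B_g(M,N)\ll q(MN)^{\frac12}\rho(g)\qquad\text{and}\qquad \B_g(M,N)\ll q^{\eps}MN\|g\|_2 .
\]
If $M$ and $N$ are only a little larger than $q^{\frac12}$, the first bound is useless unless every $\widehat g(\chi)$ has almost square-root cancellation, and the second shows no cancellation at all. The purpose of this paper is to show that amplification succeeds in this range without any algebraic information on $g$. Dirichlet characters turn out to be the only obstruction.

\begin{theorem}\label{t1}
Let $0<\eta\leq\frac12$ and $\delta:=\eta^3/10^4$. If $M,N\geq q^{\frac12+\eta}$, then for every function $g\colon G\to\C$ we have
\begin{equation}\label{main}
\B_g(M,N)\ll_\eta MN\big(\rho(g)+q^{-\delta}\|g\|_2\big).
\end{equation}
The same bound holds with $g(mn)$ in place of $g(m\overline n)$.
\end{theorem}

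The letters $\eta$ and $\delta$ keep this meaning throughout. As an example, let $q$ be prime and $g(x)=\sum_{a\leq H}\nu_a\operatorname{e}(a\overline x/q)$ with $H<q$. By the evaluation of Gauss sums, Theorem~\ref{t1} gives
\[
\sum_{a\leq H}\ \sumtwo_{\substack{m\leq M,\ n\leq N,\\(mn,q)=1}}\nu_a\alpha_m\beta_n\operatorname{e}\Big(\frac{a\,\overline{mn}}q\Big)
\ll_\eta MN\Big(\sum_a|\nu_a|^2\Big)^{\frac12}\Big(\Big(\frac Hq\Big)^{\frac12}+q^{-\delta}\Big),
\]
which goes beyond square-root cancellation in $a$ whenever $H\leq q^{1-\eps}$.

\begin{remark}
The exponent $\frac12$ cannot be lowered. Take $M=N=q^{\frac12}$, and let $\alpha_n=\beta_n$ be random signs on the primes not dividing $q$ and zero elsewhere. The fractions $m\overline n$ formed from two different such primes are distinct modulo $q$, so we may set $g(m\overline n)=\alpha_m\alpha_n$ on them and $g=0$ elsewhere. Then $\B_g(N,N)\gg N^2/\log^2N$, although $\rho(g)\ll q^{-\frac12+\eps}$ for most choices of signs. It is also essential that $m$ and $n$ are small integers. If $q$ is prime and they ran over a geometric progression of $N\leq q^{1-\eps}$ residues, then the indicator function of its ratio set would violate~\eqref{main}.
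\end{remark}

Theorem~\ref{t1} comes from a new estimate for the character sums
\[
A(\chi):=\sum_{n\leq N}\alpha_n\chi(n),\qquad |\alpha_n|\leq1 .
\]
For $N\geq q^{\frac12}$ the mean value theorem bounds $\sum_\chi|A(\chi)|^4$ by $N^{4+\eps}$, and one character with $|A(\chi)|\approx N$ already contributes that much. We prove that such peaks are the only way in which this bound can be attained.

\begin{theorem}\label{t2}
If $N\geq q^{\frac12+\eta}$, then for every $V>0$ we have
\begin{equation}\label{fourth}
\sum_{\substack{\chi\md q,\\|A(\chi)|\leq V}}|A(\chi)|^4\ll_\eta V^2N^2+N^4q^{-2\delta}.
\end{equation}
Hence the number of $\chi$ with $|A(\chi)|\geq V$ is $O_\eta(N^2V^{-2}+N^4V^{-4}q^{-2\delta})$.
\end{theorem}

For comparison, the large value estimates of Hal\'asz, Montgomery~\cite{Mon} and Huxley~\cite{Hux} improve on the mean value theorem only when $V>N^{\frac34}$. The estimate of Guth and Maynard~\cite{GM}, adapted to characters in~\cite{Che}, reaches $V>N^{\frac7{10}}$, but for a family of size $T$ its term $TN^{\frac{12}5}V^{-4}$ is smaller than $N^4V^{-4}$ only if $N>T^{\frac58}$. Theorem~\ref{t2} applies to all values of $V$ and to all lengths beyond the square root.

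We give three applications. Duke, Friedlander and Iwaniec~\cite{DFI95} and Bettin and Chandee~\cite{BC} counted solutions of the determinant equation with two arbitrary and two smooth weights. For the corresponding congruence we can take all four weights arbitrary.

\begin{corol}\label{c1}
Let $N\geq q^{\frac12+\eta}$, and let $\alpha,\beta,\alpha',\beta'$ be sequences bounded by $1$ and supported on the integers in $[1,N]$ coprime to $q$. Suppose that $|A(\chi)|\leq V$ for all non-principal $\chi$. Then, for every integer $\Delta$,
\begin{align*}
\sum_{n_1n_2-n_3n_4\equiv\Delta\md q}\alpha_{n_1}\beta_{n_2}\alpha'_{n_3}\beta'_{n_4}
&=\frac1{\varphi(q)}\sum_{\substack{n_1,n_2,n_3,n_4,\\(n_3n_4+\Delta,q)=1}}\alpha_{n_1}\beta_{n_2}\alpha'_{n_3}\beta'_{n_4}\\
&\quad+O_\eta\bigg(\frac{N^4}{\varphi(q)}\Big(\frac VN+q^{-\delta}\Big)^{\frac12}\bigg).
\end{align*}
\end{corol}

The second application concerns products of small primes in residue classes, a subject started by Erd\H os, Odlyzko and S\'ark\"ozy~\cite{EOS} (see~\cite{MT} for its history). Here, and in Remark~\ref{linear} below, we use the theorem of~\cite{OAI} that no Dirichlet $L$-function vanishes in $\Re(s)>\frac78$. Nothing else in the paper depends on it.

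\begin{corol}\label{c2}
Let $j\geq1$ and $q^{\frac12+\eta}\leq P^j\leq q$. Let $\Pi$ be the number of primes $p\leq P$ not dividing $q$, and for $a\in G$ let $r(a)$ be the number of solutions of $p_1\cdots p_{2j}\equiv a\md q$ in such primes. Then
\begin{equation}\label{variance}
\sum_{a\in G}\Big|r(a)-\frac{\Pi^{2j}}{\varphi(q)}\Big|^2\ll_{\eta,j}q^{-\delta}\,\frac{\Pi^{4j}}{\varphi(q)} .
\end{equation}
In particular, all but $O_\eta(q^{1-\delta})$ reduced classes contain a product of two primes not exceeding $q^{\frac12+\eta}$, and for large $q$ every reduced class contains a product of four such primes.
\end{corol}

For two primes the exponent $\frac12$ is plainly optimal. A zero-density estimate with exponent $C$ leads to the same statement for primes up to $q^{\frac C4+\eps}$. Huxley~\cite{Hux} has $C=\frac{12}5$ and Chen~\cite{Che} has $C=\frac73$, whereas Corollary~\ref{c2} reaches the range that would follow from the density hypothesis $C=2$. Results of this strength were known for multiplicative functions, by the method of Matom\"aki and Radziwi\l\l~\cite{MR} (see~\cite{KMT}), but that method requires integers with a small prime factor.

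Finally we return to the twisted second moment. For a polynomial of length $N\geq q^{\frac12}$ the Cauchy-Schwarz inequality gives the bound $Nq^{\frac12+\eps}$. For prime $q$ and $N\leq q^{\frac{51}{101}-\eps}$ there is an asymptotic formula~\cite{BPRZ}, based on~\cite{BC}. We obtain a power saving for every modulus and every length up to $q$ beyond the square root.

\begin{corol}\label{c3}
If $q^{\frac12+2\eta}\leq N\leq q$ and $|a_n|\leq1$, then
\[
\sum_{\chi\neq\chi_0}|L(\tfrac12,\chi)|^2\,\bigg|\sum_{n\leq N}\frac{a_n\chi(n)}{\sqrt n}\bigg|^2\ll_{\eta,\eps}Nq^{\frac12-\delta+\eps}.
\]
\end{corol}

We should say plainly what is not achieved. The main goal behind~\cite{BC} is the conjecture of~\cite{BCR} on trilinear forms, which implies the Lindel\"of hypothesis. We do not prove it, we do not improve the exponent $\frac1{12}$ of~\cite{Pas}, and Corollary~\ref{c3} is much weaker than the expected bound $q^{1+\eps}$. Also, our method needs both $M$ and $N$ to exceed $q^{\frac12}$, and we do not know whether $MN\geq q^{1+\eta}$ would suffice.

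\section{Outline of the proof of Theorem~\ref{t1}}\label{out}
Both theorems will be deduced in Section~\ref{compl} from the following weaker form of Theorem~\ref{t1}.

\begin{prop}\label{p1}
If $q^{\frac12+\eta}\leq N\leq q$ and $|g|\leq1$, then
\[
\B_g(N,N)\ll q^\eps N^2\big(q^{-\eta/144}+\rho(g)^{\eta^2/3000}\big).
\]
\end{prop}

We may assume that $q$ is large in terms of $\eta$. We extend $g$ by zero to the residues not coprime to $q$, and we assume that $\beta_n=0$ unless $(n,q)=1$. Set
\begin{equation}\label{par}
R:=q^{\eta/36},\qquad L:=R^4,\qquad D:=8LR,
\end{equation}
and let $\LL$ be the set of primes in $(L,2L]$ which do not divide $q$, so that $|\LL|\gg L/\log L$.

The terms with $m\leq N/R$ contribute at most $N^2/R$ to $\B_g(N,N)$. The others are covered by $O(\log q)$ ranges $M/2<m\leq M$ with $N/R\leq M\leq N$. Let $\B_M$ be the contribution of one range, and fix a smooth function $w\colon\R\to[0,1]$, supported on $[\frac14,2]$ and equal to $1$ on $[\frac12,1]$. Then
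\[
|\B_M|^2\leq M\sum_m w\Big(\frac mM\Big)\bigg|\sum_{n\leq N}\beta_ng(m\overline n)\bigg|^2 .
\]
We now use the amplifier of~\cite{DFI97}, written with residue classes as in~\cite{Pas}. For each $m$ we have
\[
|\LL|\sum_{n\leq N}\beta_ng(m\overline n)=\sum_{c\md m}\ \sumtwo_{\substack{\ell\in\LL,\ n\leq N,\\ \ell n\equiv c\md m}}\beta_ng(m\overline n).
\]
The Cauchy-Schwarz inequality in $c$ gives
\begin{equation}\label{amp}
|\B_M|^2\ll q^\eps N^2L^{-2}\,\mathcal D,
\end{equation}
where
\[
\mathcal D:=\sum_m w\Big(\frac mM\Big)\sum_{\substack{\ell_1,\ell_2\in\LL,\ n_1,n_2\leq N,\\ \ell_1n_1\equiv\ell_2n_2\md m}}
\beta_{n_1}\overline{\beta_{n_2}}\,g(m\overline{n}_1)\,\overline{g(m\overline{n}_2)} .
\]
The trivial bound is $\mathcal D\ll q^\eps L^2N^2$, and any power saving will do. We write $\mathcal D=\mathscr D+\mathscr O$, where $\mathscr D$ collects the terms with $\ell_1n_1=\ell_2n_2$ or $\ell_1=\ell_2$. These are counted in Section~\ref{diag}. The sum $\mathscr O$ is treated in Section~\ref{off} as follows.
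\begin{itemize}
\item In Section~\ref{s1} we write $\ell_1n_1-\ell_2n_2=dm$ and apply the Cauchy-Schwarz inequality in $n_1,n_2$. As in~\cite{BC}, all of $\ell_1,\ell_2,d$ stay inside. From here on the argument departs from~\cite{DFI97} and~\cite{BC}.
\item The kernel depends on $(n_1,n_2)$ essentially only through $n_1\overline n_2$ modulo $q$. Since there are many more pairs than residues, this ratio is almost independent of the classes of $n_1$ and $n_2$ to small moduli. We make this precise in Section~\ref{s2}.
\item In Section~\ref{s3} we use this independence to remove the condition $d\mid\ell_1n_1-\ell_2n_2$. The complementary divisor then becomes a free variable, which dilates both arguments of $g$.
\item In Section~\ref{s4} a change of variables separates $\ell_1$ from $\ell_2$. We arrive at the average which one would meet if $m$ and $n$ both had small factors.
\end{itemize}
That average is bounded in Section~\ref{dil} by means of high moments of short character sums, a device also used in~\cite{MR}. Products of the shape~\eqref{psi} below occur, with a real variable in place of $u$, in the work of Guth and Maynard~\cite{GM}, who reach them by Poisson summation and estimate them in absolute value. Here we need cancellation between them.

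\begin{rem*}
We write $\E$ for the average over a finite set. Implied constants may depend on $\eta$ and on $\eps$, a small positive number which need not be the same at each occurrence.
\end{rem*}

\section{The diagonal terms}\label{diag}
If $\ell_1n_1=\ell_2n_2$, there are $O(MLN)$ choices for $m,\ell_1,n_1$ and then $O(q^\eps)$ choices for $\ell_2,n_2$. If $\ell_1=\ell_2$ and $n_1\neq n_2$, there are $O(LN^2)$ choices for $\ell_1,n_1,n_2$, and $m$ divides the non-zero integer $\ell_1(n_1-n_2)$. Therefore
\begin{equation}\label{dbound}
\mathscr D\ll q^\eps LN^2 .
\end{equation}

\section{The off-diagonal terms}\label{off}
Let $\PP$ be the set of pairs $\ell=(\ell_1,\ell_2)$ of distinct primes in $\LL$. For a pair $y=(y_1,y_2)$ we abbreviate
\[
\ell\cdot y:=\ell_1y_1-\ell_2y_2 .
\]

\subsection{Switching to the complementary divisor}\label{s1}
Write $\mathbf n=(n_1,n_2)$. In $\mathscr O$ we have $\ell\cdot\mathbf n=dm$ with $0<|d|\leq 8LN/M\leq D$. Exchanging the indices $1$ and $2$ changes the sign of $d$ and conjugates the summand, so $\mathscr O$ is twice the real part of the sum over $d>0$. We factor $d=bk$, where $b\mid q^\infty$ and $(k,q)=1$. By Rankin's trick there are $O(q^\eps)$ possible values of $b$, and we fix one of them.

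For $u\in G_b:=(\Z/bq\Z)^*$ define
\begin{equation}\label{psi}
\Psi_{\ell,k}(u):=g(z\overline{ku})\,\overline{g(z\overline k)}\qquad\text{if }\ \ell_1u-\ell_2\equiv bz\md{bq},
\end{equation}
and $\Psi_{\ell,k}(u):=0$ if $b\nmid\ell_1u-\ell_2$. Note that $z$ is determined modulo $q$. If $(n_1n_2,q)=1$ and $u\equiv n_1\overline n_2\md{bq}$, then $\ell\cdot\mathbf n\equiv n_2(\ell_1u-\ell_2)\md{bq}$. Hence $b\mid\ell\cdot\mathbf n$ exactly when $b\mid\ell_1u-\ell_2$, and the equation $\ell\cdot\mathbf n=bkm$ gives $km\equiv n_2z\md q$. It follows that $g(m\overline n_1)\overline{g(m\overline n_2)}=\Psi_{\ell,k}(u)$.

The terms with the given $b$ thus add up to $\sum_{\mathbf n}\beta_{n_1}\overline{\beta_{n_2}}F(\mathbf n,n_1\overline n_2,\mathbf n)$, where for $y\in[0,N]^2$, $u\in G_b$ and $v\in\Z^2$ we put
\begin{equation}\label{Fdef}
F(y,u,v):=\sum_{\ell\in\PP}\ \sum_{\substack{k\geq1,\\(k,q)=1}}w\Big(\frac{\ell\cdot y}{bkM}\Big)\Psi_{\ell,k}(u)\,\one_{k\mid\ell\cdot v}.
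\end{equation}
The support of $w$ forces $k\leq D$ in this sum. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Obound}
\mathscr O\ll q^\eps N\max_b\mathscr S_b^{\frac12},\qquad
\mathscr S_b:=\sumtwo_{\substack{n_1,n_2\leq N,\\(n_1n_2,q)=1}}|F(\mathbf n,n_1\overline n_2,\mathbf n)|^2 .
\end{equation}

\subsection{Separating $q$ from the small moduli}\label{s2}
We claim that the three arguments of $F$ may be treated as independent:
\begin{equation}\label{model}
\mathscr S_b=\Big(\frac{\varphi(q)}q\Big)^2\int_{[0,N]^2}\E_{u\in G_b}\E_v|F(y,u,v)|^2\,dy+O\big(q^\eps L^4N^2R^{-1}\big).
\end{equation}
Here $v$ runs over $\Z^2$ modulo the least common multiple of all the integers $k\leq D$.

To see this, we open the square in $\mathscr S_b$ and fix $\ell,\ell'\in\PP$ and $k,k'\leq D$. The conditions $k\mid\ell\cdot\mathbf n$ and $k'\mid\ell'\cdot\mathbf n$ restrict $\mathbf n$ to at most $K^2$ classes modulo $K:=kk'$, and $K\leq D^2\leq N$. To each class we apply Lemma~\ref{equi} of the appendix, with $Q=bq$, $\Psi=\Psi_{\ell,k}\overline{\Psi_{\ell',k'}}$ and
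\[
W(y)=w\Big(\frac{\ell\cdot y}{bkM}\Big)w\Big(\frac{\ell'\cdot y}{bk'M}\Big).
\]
Each differentiation of $W$ costs a factor $O(L/M)=O(D/N)$, so we may take $X\ll D^2$. Since $\varphi(Q)/Q=\varphi(q)/q$, the main terms add up to the main term of~\eqref{model}. The errors add up to
\[
\ll L^4D^2\cdot\max_{K\leq D^2}K^2D^2(Dq)^{\frac12+\eps}\frac NK\ll L^4N^2D^7q^{-\eta+\eps},
\]
and $D^7q^{-\eta}\ll R^{-1}$ by~\eqref{par}. This proves~\eqref{model}.

\subsection{Removing the divisibility condition}\label{s3}
Let $c_r$ denote the Ramanujan sum. We insert $\one_{k\mid x}=\frac1k\sum_{r\mid k}c_r(x)$ in~\eqref{Fdef} and write $k=rt$, obtaining
\[
F(y,u,v)=\sum_{\substack{r\leq D,\\(r,q)=1}}\frac1r\sum_{\ell\in\PP}c_r(\ell\cdot v)\,T_{\ell,r}(y,u),
\]
where
\[
T_{\ell,r}(y,u):=\sum_{\substack{t\geq1,\\(t,q)=1}}\frac1t\,w\Big(\frac{\ell\cdot y}{brtM}\Big)\Psi_{\ell,rt}(u).
\]
The average $\E_vc_r(\ell\cdot v)c_{r'}(\ell'\cdot v)$ is the number of reduced residues $a$ modulo $r$ and $a'$ modulo $r'$ such that
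\[
\frac ar(\ell_1,\ell_2)\equiv\frac{a'}{r'}(\ell_1',\ell_2')\md{\Z^2}.
\]
As the two entries of $\ell$, and those of $\ell'$, are coprime, the two sides have exact orders $r$ and $r'$. So the average vanishes unless $r=r'$ and $r\mid\ell_1\ell_2'-\ell_2\ell_1'$, and it is at most $r$ in that case.

For given $\ell$ and $r$, every $\ell'\in\PP$ with $r\mid\ell_1\ell_2'-\ell_2\ell_1'$ is a multiple of $\ell$ modulo $r$. Two different such pairs therefore have a non-zero determinant divisible by $r$, and the corresponding ratios $\ell_1'/\ell_2'\in(\frac12,2)$ are at least $r/4L^2$ apart. Since $r\leq D\ll L^2$, the number of these $\ell'$ is $O(L^2/r)$. Using $2|T_{\ell,r}T_{\ell',r}|\leq|T_{\ell,r}|^2+|T_{\ell',r}|^2$ we get
\[
\E_v|F(y,u,v)|^2\ll L^2\sum_r\frac1{r^2}\sum_{\ell\in\PP}|T_{\ell,r}(y,u)|^2 .
\]
Together with~\eqref{model}, this gives
\begin{equation}\label{Sbound}
\mathscr S_b\ll L^4N^2\Big(\frac{q^\eps}R+\sum_r\frac{\mathscr T_{b,r}}{r^2}\Big),
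\end{equation}
where
\[
\mathscr T_{b,r}:=\frac1{L^2N^2}\sum_{\ell\in\PP}\int_{[0,N]^2}\E_{u\in G_b}|T_{\ell,r}(y,u)|^2\,dy .
\]

In $T_{\ell,r}$ the variable $t$ lies in an interval of the form $[\xi,8\xi]$, so $T_{\ell,r}\ll1$. Moreover, $T_{\ell,r}$ vanishes unless $\ell_1u\equiv\ell_2\md b$. Hence $\mathscr T_{b,r}\ll1/\varphi(b)$, and the terms of~\eqref{Sbound} with $r>R$ or $b>R$ are absorbed by $q^\eps/R$.

\subsection{Separating the two primes}\label{s4}
Now let $b,r\leq R$. We have $T_{\ell,r}=0$ if $\ell\cdot y\leq0$, and for each $\ell$ the set of $y$ with $0<\ell\cdot y\leq LN/R$ has measure $O(N^2/R)$. For the remaining $y$ the support of $w$ gives
\[
D\geq t\geq\frac{\ell\cdot y}{2brM}\geq\frac L{2R^3}=\frac R2 .
\]
We split this range into $O(\log q)$ sets
\begin{equation}\label{Ydef}
\Y:=\{Y<t\leq2Y:\ (t,q)=1\},\qquad R/4\leq Y\leq D .
\end{equation}
By Mellin inversion, $w(x)=\int_\R\widetilde w(s)x^{is}\,ds$ for $x>0$, with $\widetilde w$ integrable. The factor $(\ell\cdot y/brM)^{is}$ has modulus $1$ and does not depend on $t$, and so
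\begin{equation}\label{Tbound}
\mathscr T_{b,r}\ll\frac1R+q^\eps\sup_{Y,s}\frac1{L^2}\sum_{\ell_1,\ell_2\in\LL}\ \E_{u\in G_b}\bigg|\sum_{t\in\Y}\frac{\Psi_{\ell,rt}(u)}{t^{1+is}}\bigg|^2 .
\end{equation}
Here we have restored the terms $\ell_1=\ell_2$ by positivity, with $\Psi_{\ell,k}$ still defined by~\eqref{psi}.

We open the square. For $t,t'\in\Y$ put $h(x):=g(x\,\overline{rt})\,\overline{g(x\,\overline{rt'})}$. In the notation of~\eqref{psi},
\[
\Psi_{\ell,rt}(u)\overline{\Psi_{\ell,rt'}(u)}=h(z\overline u)\,\overline{h(z)} .
\]
The map $u\mapsto z$ is a bijection from $\{u\in G_b:\ b\mid\ell_1u-\ell_2\}$ onto the residues $z$ modulo $q$ with $(bz+\ell_2,q)=1$, and only $z\in G$ contribute. We substitute $z=\ell_2x$. Then $u\equiv\overline\ell_1\ell_2(bx+1)\md q$, and therefore
\[
z\overline u\equiv\ell_1x^*\md q,\qquad\text{where }\ x^*:=x\,\overline{(bx+1)} .
\]
Each prime now occurs in only one of the two factors, and the conditions on $x$ involve neither. Thus
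\[
\sum_{\ell_1,\ell_2\in\LL}\ \E_{u\in G_b}\Psi_{\ell,rt}(u)\overline{\Psi_{\ell,rt'}(u)}
=\frac1{\varphi(bq)}\sum_{\substack{x\in G,\\(bx+1,q)=1}}\ \sum_{\ell_1\in\LL}h(\ell_1x^*)\ \overline{\sum_{\ell_2\in\LL}h(\ell_2x)} .
\]
The map $x\mapsto x^*$ is injective, because $\overline{x^*}=\overline x+b$. By the Cauchy-Schwarz inequality the last expression is at most $\E_{x\in G}|\sum_{p\in\LL}h(px)|^2$ in absolute value. Replacing $x$ by $rx$, we deduce from~\eqref{Tbound} that
\begin{equation}\label{TU}
\mathscr T_{b,r}\ll R^{-1}+q^\eps\sup_Y\mathscr U(\LL,\Y),
\end{equation}
where
\[
\mathscr U(\LL,\Y):=\E_{t,t'\in\Y}\ \E_{x\in G}\Big|\E_{p\in\LL}g(px\overline t)\,\overline{g(px\overline{t'})}\Big|^2 .
\]

\section{Averaging over short dilations}\label{dil}
\begin{lemma}\label{box}
Let $|g|\leq1$ and $\kappa,C\geq1$. Suppose that both $\mathcal Z=\LL$ and $\mathcal Z=\Y$ satisfy
\begin{equation}\label{mom}
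\sum_{\chi\md q}\Big|\E_{a\in\mathcal Z}\chi(a)\Big|^{2\kappa}\leq C .
\end{equation}
Then $\mathscr U(\LL,\Y)\leq3C^2\rho(g)^{2/(\kappa+1)^2}$.
\end{lemma}
\begin{proof}
We may assume $\rho:=\rho(g)>0$. Put $\mu:=\rho^{1/(\kappa+1)}$, $\lambda:=\mu^{1/(\kappa+1)}$ and $h_{t,t'}(x):=g(x\overline t)\overline{g(x\overline{t'})}$. By Parseval's identity,
\[
\mathscr U(\LL,\Y)=\sum_\chi\Big|\E_{p\in\LL}\chi(p)\Big|^2J(\chi),\qquad J(\chi):=\E_{t,t'\in\Y}|\widehat{h}_{t,t'}(\chi)|^2,
\]
and $\sum_\chi J(\chi)\leq1$. Opening the square, we find
\[
J(\chi)=\E_{x,x'\in G}\overline\chi(x)\chi(x')\Big|\E_{t\in\Y}g(x\overline t)\,\overline{g(x'\overline t)}\Big|^2\leq J(\chi_0).
\]
By~\eqref{mom}, at most $C\lambda^{-2\kappa}$ characters have $|\E_{p\in\LL}\chi(p)|>\lambda$. Hence
\begin{equation}\label{UJ}
\mathscr U(\LL,\Y)\leq\lambda^2+C\lambda^{-2\kappa}J(\chi_0).
\end{equation}
Next, $\widehat h_{t,t'}(\chi_0)=\sum_\psi|\widehat g(\psi)|^2\overline\psi(t)\psi(t')$, so that
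\[
J(\chi_0)=\sum_{\psi,\psi'}|\widehat g(\psi)|^2|\widehat g(\psi')|^2\Big|\E_{t\in\Y}\overline\psi\psi'(t)\Big|^2 .
\]
For each $\psi$, the last average exceeds $\mu$ in absolute value for at most $C\mu^{-2\kappa}$ characters $\psi'$. Since $\|g\|_2\leq1$, we get $J(\chi_0)\leq\mu^2+C\mu^{-2\kappa}\rho^2\leq2C\mu^2$. Inserting this in~\eqref{UJ} gives $\mathscr U(\LL,\Y)\leq3C^2\lambda^2$, as required.
\end{proof}

We apply the lemma with $\kappa:=\lceil36/\eta\rceil$. The set~\eqref{Ydef} has $Y\varphi(q)/q+O(q^\eps)$ elements. Thus each of $\LL$ and $\Y$ is a set of $\gg Zq^{-\eps}$ integers in $[1,2Z]$, for some $Z$ with $R/4\leq Z\leq q$, and in particular $Z^\kappa\gg q$. By orthogonality and the divisor bound, the left hand side of~\eqref{mom} is
\[
\ll q^\eps\,\frac q{Z^{2\kappa}}\,Z^\kappa\Big(\frac{Z^\kappa}q+1\Big)\ll q^\eps .
\]
So we may take $C\ll q^\eps$, and~\eqref{Sbound} and~\eqref{TU} give
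\[
\mathscr S_b\ll q^\eps L^4N^2\big(R^{-1}+\rho(g)^{2/(\kappa+1)^2}\big).
\]
We combine this with~\eqref{Obound}, \eqref{dbound} and~\eqref{amp}, and sum over $M$. The result is
\[
\B_g(N,N)\ll q^\eps N^2\big(R^{-\frac14}+\rho(g)^{1/(2(\kappa+1)^2)}\big).
\]
Since $\kappa+1\leq37/\eta$ and $\rho(g)\leq1$, Proposition~\ref{p1} follows.

\section{Completion of the proofs of Theorems~\ref{t1} and~\ref{t2}}\label{compl}
Let $N\geq q^{\frac12+\eta}$, and let $\X_A$ be the set of characters with $|A(\chi)|>Nq^{-\eta/3}$. By Lemma~\ref{HM} of the appendix,
\begin{equation}\label{large}
|\X_A|\ll q^{2\eta/3},\qquad\sum_{\chi\in\X_A}|A(\chi)|^2\ll N^2 .
\end{equation}
We shall prove that
\begin{equation}\label{key}
\sum_{\chi\notin\X_A}|A(\chi)|^4\ll N^4q^{-2\delta}.
\end{equation}
If $N>q$ this follows from $\sum_\chi|A(\chi)|^2\ll N^2$, so we assume $N\leq q$. For $u\in G$ put
\[
f(u):=\frac{\varphi(q)}{N^2}\sumtwo_{\substack{m,n\leq N,\ (mn,q)=1,\\ m\overline n\equiv u\md q}}\overline{\alpha_m}\alpha_n,
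\qquad\text{so that}\qquad\widehat f(\chi)=\frac{|A(\chi)|^2}{N^2}.
\]
We write $f=f^\sharp+f^\flat$ with $f^\sharp:=\sum_{\chi\in\X_A}\widehat f(\chi)\chi$. Then $f^\sharp\ll1$ pointwise by~\eqref{large}, we have $\rho(f^\flat)\leq q^{-2\eta/3}$, and~\eqref{key} asserts that $\|f^\flat\|_2^2\ll q^{-2\delta}$.

The function $f^\flat$ need not be bounded, so we modify it slightly before using Proposition~\ref{p1}. Let $f_0$ be defined like $f$, with every $\alpha_n$ replaced by $1$. Then $|f|\leq f_0$ and $0\leq\widehat f_0(\chi_0)\leq1$, and~\eqref{CS} gives
\[
\|f_0-\widehat f_0(\chi_0)\|_2^2\ll q^{1+\eps}N^{-2}\leq q^{-2\eta+\eps}.
\]
On the set $\mathcal E:=\{u:\ f_0(u)>2\}$ we have $f_0\leq2(f_0-\widehat f_0(\chi_0))$, and hence $\|f\one_{\mathcal E}\|_2\ll q^{-\eta+\eps}$. It follows that the function
\[
g:=f^\flat-f\one_{\mathcal E}=f\one_{G\setminus\mathcal E}-f^\sharp
\]
satisfies both $g\ll1$ and $\rho(g)\ll q^{-2\eta/3}$. Now
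\[
\|f^\flat\|_2^2=\E_{u\in G}f(u)\overline{f^\flat(u)}
=\frac1{N^2}\sumtwo_{\substack{m,n\leq N,\\(mn,q)=1}}\overline{\alpha_m}\alpha_n\,\overline{g(m\overline n)}+\|f\one_{\mathcal E}\|_2^2 .
\]
By Proposition~\ref{p1}, applied to a constant multiple of $\overline g$, the right hand side is $O(q^{-\eta^3/4500+\eps})$. Since $2\delta=\eta^3/5000$, this proves~\eqref{key}.

The bound~\eqref{fourth} is immediate from~\eqref{large} and~\eqref{key}. The count of large values follows by applying~\eqref{fourth} with $2V,4V,\dots$ in place of $V$ and summing. This proves Theorem~\ref{t2}.

For Theorem~\ref{t1}, let $A(\chi)=\sum_{m\leq M}\alpha_m\chi(m)$ and $B(\chi)=\sum_{n\leq N}\beta_n\chi(n)$. Then
\[
\B_g(M,N)=\sum_\chi\widehat g(\chi)A(\chi)B(\overline\chi).
\]
Let $\X$ consist of the characters with $\chi\in\X_A$ or $\overline\chi\in\X_B$. Since $|\X|\ll q^{2\eta/3}$, Lemma~\ref{HM} and the Cauchy-Schwarz inequality show that these contribute $O(MN\rho(g))$. By H\"older's inequality and~\eqref{key}, the other characters contribute at most
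\[
\|g\|_2\Big(\sum_{\chi\notin\X_A}|A(\chi)|^4\Big)^{\frac14}\Big(\sum_{\chi\notin\X_B}|B(\chi)|^4\Big)^{\frac14}\ll MNq^{-\delta}\|g\|_2 .
\]
This is~\eqref{main}. For the kernel $g(mn)$ one only has to replace $B(\overline\chi)$ by $B(\chi)$.

\begin{remark}\label{linear}
The zero-free half-plane of~\cite{OAI} implies, by the usual contour integration, that the averages of every non-principal character over $\LL$ and over $\Y$ are $O(q^\eps R^{-\frac18})$. The proof of Lemma~\ref{box} then gives $\mathscr U(\LL,\Y)\ll q^\eps R^{-\frac14}+\rho(g)^2$, and all our results hold with $\delta=\eta/1200$. We have not tried to optimize either value of $\delta$.
\end{remark}

\section{Proofs of the corollaries}
\subsection{Proof of Corollary~\ref{c1}}
Put $c(a):=\sum_{n_1n_2\equiv a}\alpha_{n_1}\beta_{n_2}$ and $c'(a):=\sum_{n_3n_4\equiv a}\alpha'_{n_3}\beta'_{n_4}$, so that the sum to be evaluated is $\sum_{a\md q}c(a+\Delta)c'(a)$. Theorem~\ref{t2} with $V=N$ shows that the character sums attached to $\beta$, $\alpha'$ and $\beta'$ have fourth moment $O(N^4)$. Hence $\sum_a|c'(a)|^2\ll N^4/\varphi(q)$. By~\eqref{fourth} we also have
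\[
\sum_{a\in G}\Big|c(a)-\frac{A(\chi_0)B(\chi_0)}{\varphi(q)}\Big|^2=\frac1{\varphi(q)}\sum_{\chi\neq\chi_0}|A(\chi)B(\chi)|^2\ll\frac{N^4}{\varphi(q)}\Big(\frac VN+q^{-\delta}\Big).
\]
Since $c$ vanishes outside $G$, the corollary follows from the Cauchy-Schwarz inequality.

\subsection{Proof of Corollary~\ref{c2}}
We may assume that $q$ is large, so that $\Pi\gg P/\log P$. The sum $A(\chi):=\frac1{j!}\big(\sum_{p\leq P}\chi(p)\big)^j$ has length $N=P^j$ and coefficients bounded by $1$. By~\cite{OAI} and the explicit formula, $\sum_{p\leq P}\chi(p)\ll P^{\frac78}\log^2q$ for $\chi\neq\chi_0$, and so $A(\chi)\ll N^{\frac9{10}}$. By Parseval's identity and Theorem~\ref{t2}, the left hand side of~\eqref{variance} equals
\[
\frac{j!^4}{\varphi(q)}\sum_{\chi\neq\chi_0}|A(\chi)|^4\ll\frac{P^{4j}}{\varphi(q)}\big(q^{-\frac1{10}}+q^{-2\delta}\big),
\]
which proves~\eqref{variance}. Each class with $r(a)=0$ contributes $\Pi^{4j}/\varphi(q)^2$ to the left hand side, so there are $O(q^{1-\delta})$ such classes. Finally, for any $a_0\in G$, the Cauchy-Schwarz inequality and~\eqref{variance} give
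\[
\sum_{a\in G}r(a)r(a_0\overline a)=\frac{\Pi^{4j}}{\varphi(q)}\big(1+O(q^{-\delta})\big).
\]
The last two assertions of the corollary are the case $j=1$.

\subsection{Proof of Corollary~\ref{c3}}
We use the classical bound $\sum_{\chi\neq\chi_0}|L(\frac12,\chi)|^4\ll q^{1+\eps}$ (see~\cite{Mon}) and the bound $L(\frac12,\chi)\ll q^{\frac3{16}+\eps}$ of Burgess~\cite{Bur}. After a dyadic subdivision it is enough to estimate
\[
\frac1{N'}\sum_{\chi\neq\chi_0}|L(\tfrac12,\chi)|^2|A(\chi)|^2,
\]
where $A$ has length $N'\leq N$ and coefficients bounded by $1$. If $N'<q^{\frac12+\eta}$, then $\sum_\chi|A(\chi)|^4\ll q^\eps(qN'^2+N'^4)$, and the Cauchy-Schwarz inequality gives the bound $q^{1+\eta+\eps}\leq Nq^{\frac12-\eta+\eps}$. Otherwise, the characters in $\X_A$ contribute $O(N'q^{\frac38+\eps})$ by~\eqref{large}, and the remaining ones contribute $O(N'q^{\frac12-\delta+\eps})$ by~\eqref{key}.

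\appendix
\section{Appendix: two lemmas on character sums}
Cochrane and Shi~\cite{CS} proved that for every modulus $Q$ and all integers $a$ and $H\geq1$,
\begin{equation}\label{CS}
\sum_{\substack{\chi\md Q,\\ \chi\neq\chi_0}}\Big|\sum_{a<n\leq a+H}\chi(n)\Big|^4\ll Q^{1+\eps}H^2 .
\end{equation}
We need the following consequence.

\begin{lemma}\label{equi}
Let $1\leq K\leq N$ with $(K,Q)=1$, let $v\in\Z^2$, and let $\Psi$ be a function on $(\Z/Q\Z)^*$ with $|\Psi|\leq1$. Let $W$ be a smooth function on $[0,N]^2$ with $|\partial_1^i\partial_2^jW|\leq XN^{-i-j}$ for $i,j\in\{0,1\}$. Then
\[
\sumtwo_{\substack{n_1,n_2\leq N,\ (n_1n_2,Q)=1,\\ \mathbf n\equiv v\md K}}W(\mathbf n)\Psi(n_1\overline n_2)
=\Big(\frac{\varphi(Q)}{QK}\Big)^2\E_u\Psi(u)\int_{[0,N]^2}W+O\Big(\frac{XQ^{\frac12+\eps}N}K\Big).
\]
\end{lemma}
\begin{proof}
By partial summation in each variable, it suffices to prove the formula with $X=1$ when $W$ is the indicator function of a rectangle $[0,y_1]\times[0,y_2]\subseteq[0,N]^2$. In that case the left hand side equals
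\[
\sum_{\chi\md Q}\widehat\Psi(\chi)S_1(\chi)\overline{S_2(\chi)},\qquad S_i(\chi):=\sum_{\substack{n\leq y_i,\\ n\equiv v_i\md K}}\chi(n).
\]
M\"obius inversion gives $S_i(\chi_0)=\varphi(Q)y_i/QK+O(Q^\eps)$, which produces the main term with an admissible error. Since $\chi(v_i+Kx)=\chi(K)\chi(x+v_i\overline K)$, the sum $S_i(\chi)$ is, up to a factor of modulus $1$, a character sum over an interval of length $O(N/K)$ which does not depend on $\chi$. By H\"older's inequality, \eqref{CS} and $\sum_\chi|\widehat\Psi(\chi)|^2\leq1$, the non-principal characters contribute $O(Q^{\frac12+\eps}N/K)$.
\end{proof}

The second lemma is a standard case of the Hal\'asz-Montgomery method.

\begin{lemma}\label{HM}
Let $A(\chi)$ have length $N\geq q^{\frac12+\eta}$ and coefficients bounded by $1$. Then $|A(\chi)|>Nq^{-\eta/3}$ for $O(q^{2\eta/3})$ characters, and every set $\X$ of $O(q^{2\eta/3})$ characters satisfies $\sum_{\chi\in\X}|A(\chi)|^2\ll N^2$.
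\end{lemma}
\begin{proof}
For any set $\X$, the matrix $\big(\sum_{n\leq N}\chi\overline{\chi'}(n)\big)_{\chi,\chi'\in\X}$ has diagonal entries at most $N$, and its other entries are $O(q^{\frac12}\log q)$ by the P\'olya-Vinogradov inequality. Its norm is at most its largest absolute row sum, so by duality
\[
\sum_{\chi\in\X}|A(\chi)|^2\ll N^2\big(1+|\X|\,q^{-\eta}\log q\big).
\]
This gives the second assertion. If $|A(\chi)|>Nq^{-\eta/3}$ throughout $\X$, the left hand side is at least $|\X|N^2q^{-2\eta/3}$, and the first assertion follows.
\end{proof}

\end{document}
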